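\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Ein}{\mathsf{Ein}^3}
\newcommand{\Sp}{\mathsf{Sp}(4,\R)}
\newcommand{\End}{\mathsf{End}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\title{Lightlike Polygons and Hyperbolic Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Lorentzian Kleinian manifold is a quotient of a domain in the Einstein universe by a discrete conformal group. We show that closed hyperbolic $3$-manifolds from infinitely many commensurability classes arise in this way. The groups are free Anosov subgroups of $\Sp$, and the signs of the symplectic products between their limit photons force the quotient to be hyperbolic. These groups are not virtually Schottky groups bounded by tori or crooked surfaces.
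\end{abstract}
\maketitle

\section{Introduction}

The Einstein universe $\Ein$ is the Lorentzian counterpart of the conformal $3$-sphere. Its orientable double cover $X$ is diffeomorphic to $S^2\times S^1$. A \emph{Lorentzian Kleinian manifold} is the quotient of a connected open subset of $X$ by a group of conformal transformations acting freely and properly discontinuously (Frances~\cite{Frances}). The uniformization problem in this geometry asks which closed $3$-manifolds are obtained.

Six of Thurston's eight geometries have long been known to occur. Quotients of Minkowski space give Euclidean, $\mathsf{Nil}$ and $\mathsf{Sol}$ manifolds \cite{AM}. Quotients of anti-de Sitter space give $\widetilde{\mathsf{SL}}(2,\R)$ manifolds \cite{KR}. The space $X$ itself is modeled on $S^2\times\R$, and the quotient of the future cone by a cocompact Fuchsian group and a homothety is modeled on $\mathsf H^2\times\R$. Spherical manifolds do not occur, since the domain would be compact and hence equal to $X$. To our knowledge, the hyperbolic case has remained open. The corresponding problem in spherical CR geometry was solved by Schwartz~\cite{Schwartz}.

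Guichard-Wienhard~\cite{GW} associate a closed Lorentzian Kleinian manifold $\Omega/\Gamma$ to every free subgroup $\Gamma\subset\Sp$ which is Anosov with respect to the stabilizer of a line. The domain $\Omega\subset X$ is the complement of a compact family $\Lambda$ of disjoint lightlike geodesics, or \emph{photons}. The standard examples are Schottky groups. Their fundamental domains are bounded by tubes around photons \cite{Frances} or by crooked surfaces \cite{CFL,BCFG}, so the quotients are glued along tori. For classical Kleinian groups, Maskit~\cite{Maskit} proved that every convex cocompact free group is a Schottky group. Our main result shows that Lorentzian free groups behave differently, and it settles the hyperbolic case.

\begin{thm}\label{thm:main}
There exist free Anosov subgroups $\Gamma\subset\Sp$ for which $\Omega/\Gamma$ is a closed hyperbolic $3$-manifold. Moreover:
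\begin{itemize}
\item for every $k\geq2$, this holds on a nonempty open set of representations of the free group of rank $k$;
\item every lattice in $\Sp$ contains such a group;
\item the manifolds $\Omega/\Gamma$ represent infinitely many commensurability classes.
\end{itemize}
\end{thm}

Together with the examples above, this gives

\begin{cor}
A Thurston geometry is carried by some closed Lorentzian Kleinian $3$-manifold if and only if it is not spherical.
\end{cor}

The proof rests on a criterion for hyperbolicity which involves only signs. Photons correspond to lines in a $4$-dimensional symplectic vector space $(\V,\omega)$. We call four photons $[v_1],\dots,[v_4]$ \emph{tangled} if the three numbers
\begin{equation}\label{eq:p}
\begin{aligned}
p_1&=\omega(v_1,v_2)\,\omega(v_3,v_4),\\
p_2&=\omega(v_1,v_3)\,\omega(v_4,v_2),\\
p_3&=\omega(v_1,v_4)\,\omega(v_2,v_3)
\end{aligned}
\end{equation}
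are all positive or all negative. This condition does not depend on the order of the photons or on the vectors representing them.

\begin{thm}\label{thm:criterion}
Let $\Gamma\subset\Sp$ be a free Anosov group of rank at least $2$. Suppose that:
\begin{itemize}
\item[(T1)] for every partition of $\Lambda$ into two nonempty closed sets, some tangled quadruple has two photons in each set;
\item[(T2)] any two photons of $\Lambda$ belong to a tangled quadruple in $\Lambda$.
\end{itemize}
Then $\Omega/\Gamma$ is hyperbolic.
\end{thm}

We then construct groups satisfying (T1) and (T2) by pairing the corners of a polygon whose sides are photons. The generators are projectively close to linear maps of rank two. As a result, the limit photons near each side split into two clusters, which the preceding side tells apart. The groups are shown to be Anosov by the method of invariant multicones of Avila-Bochi-Yoccoz~\cite{ABY} and Bochi-Potrie-Sambarino~\cite{BPS}.

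Finally, we show in Theorem~\ref{thm:crooked} that these groups have no Schottky domain bounded by tori or crooked surfaces, even after deforming them or passing to a subgroup of finite index. Earlier, Danciger-Gu\'eritaud-Kassel~\cite{DGK} found free groups acting properly on anti-de Sitter space with no fundamental domain bounded by crooked planes in that space.

\section*{Notations and terminology}

We write $[v]\in\Proj(\V)$ for the line spanned by $v$, and $\Proj(B)$ for the image of a set $B$ of nonzero vectors. The \emph{adjoint} of $A\in\End(\V)$ is defined by $\omega(Av,w)=\omega(v,A^*w)$, so that $g^*=g^{-1}$ for $g\in\Sp$. A Euclidean norm on $\V$ is fixed, and $\sigma_1(A)\geq\sigma_2(A)$ denote the two largest singular values.

A $3$-manifold is \emph{hyperbolic} if it has a complete Riemannian metric of curvature $-1$ and finite volume. Tori are smooth and embedded, and \emph{incompressible} means $\pi_1$-injective. We use three standard facts about orientable $3$-manifolds (see \cite{Hatcher,Thurston,AFW}).
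\begin{itemize}
\item[(F1)] A manifold with an irreducible cover is irreducible. In an irreducible manifold, a compressible torus bounds a solid torus or lies in a ball.
\item[(F2)] A closed irreducible manifold with $b_1\geq2$ and no incompressible torus is hyperbolic. This follows from the torus theorem and Thurston's hyperbolization of Haken manifolds.
\item[(F3)] In a hyperbolic manifold, every incompressible torus cuts off a product neighborhood of one cusp. A loop which is freely homotopic arbitrarily far into two different cusps is contractible.
\end{itemize}

\section{Einstein geometry}

This section sets up the symplectic model of $X$ and recalls the properties of Anosov groups that we need. See \cite{Primer,BCFG} for more on the model.

\subsection{Photons and time slices}

The space $\Ein$ is the Grassmannian of Lagrangian planes in $\V$, and $X$ is the space of oriented Lagrangian planes. The connected group $\Sp$ acts conformally on both. A point $a\in\Proj(\V)$ determines the \emph{photon}
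\[ \{P\in X\mid a\subset P\}, \]
which we also denote by $a$. Two photons $[v],[w]$ are disjoint exactly when $\omega(v,w)\neq0$.

Identify $\V$ with the quaternions, with units $I,J,K$, so that $\omega(u,v)=\langle Iu,v\rangle$. An oriented plane with positive orthonormal basis $(u,v)$ is a complex line for left multiplication by the unit imaginary quaternion $q=vu^{-1}$, and $q$ depends only on the oriented plane. Since $\omega(u,qu)=\langle I,q\rangle$, the plane is Lagrangian if and only if
\[ q=J_t:=\cos(t)J+\sin(t)K \]
for some $t\in S^1=\R/2\pi\Z$. This defines a fibration $t\colon X\to S^1$. Its fiber $S_t$ is the complex projective line of $(\V,J_t)$. The photon $[v]$ meets $S_t$ in the single point $\R v+\R J_tv$. In particular, \emph{no photon is contractible in $X$}.

The form
\begin{equation}\label{eq:delta}
\delta_t(u,v):=\omega(u,v)-\ii\,\omega(J_tu,v)
\end{equation}
is alternating and satisfies $\delta_t(J_tu,v)=\ii\,\delta_t(u,v)$. It is therefore a complex determinant on $(\V,J_t)$. Its real part does not depend on $t$, and $\delta_{t+\pi}=\overline{\delta_t}$.

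Let $a=[v]$ and $b=[w]$ be disjoint photons. Sending the point of $S_t$ spanned by $u$ to $\big(\delta_t(u,v)/\delta_t(u,w),\,t\big)$ identifies $X$ with $\C\Proj^1\times S^1$, and gives
\begin{equation}\label{eq:Y}
Y_{ab}:=X\setminus(a\cup b)\ \cong\ \C^*\times S^1\ \cong\ T^2\times\R .
\end{equation}

\subsection{Anosov groups}\label{sec:anosov}

A representation of a finitely generated free group in $\Sp$ is \emph{Anosov} if there are $C>0$ and $\kappa<1$ such that
\[ \sigma_2(\gamma)/\sigma_1(\gamma)\leq C\kappa^{n} \]
whenever $\gamma$ is the image of a reduced word of length $n$. By \cite{KLP,BPS}, this agrees with the definition in \cite{GW} for the stabilizer of a line. Such a representation is faithful and discrete. Its image $\Gamma$, which we assume to have rank at least $2$, has the following properties \cite{GW,BPS,GGKW}.
\begin{itemize}
\item There is an equivariant homeomorphism from $\partial\Gamma$ onto a Cantor set $\Lambda\subset\Proj(\V)$ of pairwise disjoint photons, the \emph{limit photons}. An infinite reduced word with prefixes $\gamma_n$ is sent to the limit of the major axes of the images of the unit ball under $\gamma_n$.
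\item Every $\gamma\neq1$ is proximal. Its attracting line $\gamma^+$ lies in $\Lambda$, and its repelling hyperplane is the $\omega$-orthogonal of $\gamma^-:=(\gamma^{-1})^+$.
\item Anosov representations form an open set, on which the map $\partial\Gamma\to\Proj(\V)$ varies continuously.
\item The group $\Gamma$ acts properly discontinuously and cocompactly on the complement $\Omega\subset X$ of the limit photons \cite[Theorem~8.6]{GW}.
\end{itemize}
Each slice $\Omega\cap S_t$ is a sphere minus a Cantor set, so $\Omega$ is connected. Hence $M:=\Omega/\Gamma$ is a closed connected orientable $3$-manifold, and $\pi_1(M)$ surjects onto $\Gamma$.

\begin{lem}\label{lem:dynamics}
Let $\gamma\in\Gamma\setminus\{1\}$, and let $D\subset X$ be a compact set disjoint from the photon $\gamma^-$. Every neighborhood of the photon $\gamma^+$ contains $\gamma^nD$ for all large $n$.
\end{lem}
\begin{proof}
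A Lagrangian plane which does not contain $\gamma^-$ is not orthogonal to $\gamma^-$. So each $P\in D$ contains a line at distance bounded below from the repelling hyperplane of $\gamma$. The images of these lines under $\gamma^n$ converge uniformly to $\gamma^+$.
\end{proof}

\section{Quadruples of photons}

Four disjoint photons form a closed pure braid in $S^2\times S^1$. The signs of the products \eqref{eq:p} give information about this braid.

\begin{prop}\label{prop:tangled}
The complement in $X$ of a tangled quadruple is hyperbolic.
\end{prop}
\begin{proof}
Define $P_1(t),P_2(t),P_3(t)$ by replacing $\omega$ with $\delta_t$ in \eqref{eq:p}. These numbers are nonzero, and their sum vanishes by the Pl\"ucker relation. They define a loop $\ell$ in the thrice-punctured sphere
\[ \Sigma=\{[P_1:P_2:P_3]\mid P_1+P_2+P_3=0,\ P_1P_2P_3\neq0\}. \]
The point $\ell(t)$ is the cross-ratio of the four points in which the photons meet $S_t$. Trivialize $X$ so that the first three photons sit at the punctures. The fourth photon then traces out $\ell$, and the complement is the mapping torus of the point-pushing map along $\ell$.

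By Kra's theorem \cite{Kra}, this map is pseudo-Anosov if $\ell$ fills $\Sigma$, that is, if $\ell$ is neither contractible nor homotopic to a multiple of a loop around a puncture. In that case the mapping torus is hyperbolic, by Thurston's theorem \cite{Otal}.

By \eqref{eq:delta}, the number $P_k(t)/p_k$ is a product of two complex numbers with real part $1$. Let $\alpha_k(t)$ be the sum of their principal arguments. Then $\alpha_k$ is a continuous real function on $S^1$, and $\alpha_k(t+\pi)=-\alpha_k(t)$. Because the $p_k$ have the same sign,
\[ \beta:=(\alpha_1-\alpha_3,\ \alpha_2-\alpha_3) \]
is a continuous choice of arguments for $(P_1/P_3,P_2/P_3)$ along $\ell$. No such choice exists along a nonzero multiple of a loop around a puncture.

Suppose that $\ell$ is contractible. Then $\beta$ extends, as a choice of arguments, over a disc spanning $\ell$. The extension never equals $(0,0)$, since $P_1/P_3+P_2/P_3=-1$. But $\beta$ is an odd map from the circle to $\R^2\setminus\{0\}$, so its winding number is odd. This is a contradiction.
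\end{proof}

\section{Hyperbolic quotients}

In this section we prove Theorem~\ref{thm:criterion}. We rule out incompressible tori in $M$ by studying their lifts to $\Omega$.

Every closed connected surface in $\Omega$ separates $X$, because it misses a photon and a photon generates $H_1(X)$. Each limit photon lies on one side of the surface.

\begin{lem}\label{lem:sides}
A torus $T\subset\Omega$ which is incompressible in $\Omega$ has limit photons on both sides.
\end{lem}
\begin{proof}
Perturb $T$ so that $t|_T$ is a circle-valued Morse function with distinct critical values. Finitely many regular level circles cut $T$ into discs, annuli and pairs of pants. If all these circles separated $T$, then $T$ would be a sphere. So some level circle $c\subset S_t$ is essential in $T$, and therefore in $\Omega$.

Each of the two discs bounded by $c$ in $S_t$ must then meet a limit photon. Call these photons $a$ and $b$. By \eqref{eq:Y}, the circle $c$ is not contractible in $Y_{ab}$, so $T$ does not lie in a ball in $Y_{ab}$.

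If $T$ is incompressible in $Y_{ab}\cong T^2\times\R$, then it is nonzero in $H_2(Y_{ab})$, and so it separates $a$ from $b$. Otherwise $T$ bounds a solid torus in $Y_{ab}$, by (F1). This solid torus is not contained in $\Omega$, so it contains a limit photon. The photon $a$ lies on the other side.
\end{proof}

\begin{lem}\label{lem:notorus}
If \textup{(T1)} holds, then no torus $T\subset\Omega$ has limit photons on both sides.
\end{lem}
\begin{proof}
Such a torus would partition $\Lambda$ into two nonempty closed sets. Choose a tangled quadruple with $a,a'$ on one side and $b,b'$ on the other, and let $N$ be its complement. Since $T$ separates the two ends of $Y_{ab}$, it projects to $T^2$ with nonzero degree. Thus $T$ is incompressible in $Y_{ab}$, and hence in $N\subset Y_{ab}$. Each side of $T$ contains two ends of $N$. This contradicts Proposition~\ref{prop:tangled} and (F3).
\end{proof}

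\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
A sphere in $\Omega$ separates $X\cong S^2\times S^1$, so it bounds a ball in $X$. The ball contains no photon, and therefore lies in $\Omega$. Hence $\Omega$ and $M$ are irreducible. Since $b_1(M)\geq2$, by (F2) it is enough to show that $M$ has no incompressible torus.

Suppose that $T$ is one. The image of $\pi_1(T)$ in the free group $\Gamma$ is trivial or infinite cyclic. If it is trivial, then $T$ lifts to an incompressible torus in $\Omega$, contrary to Lemmas~\ref{lem:sides} and~\ref{lem:notorus}. So a component of the preimage of $T$ is an open annulus $A\subset\Omega$ with stabilizer $\langle\gamma\rangle$, where $\gamma\neq1$. Its core curve $c$ is not contractible in $\Omega$.

By (T2), the photons $\gamma^+$ and $\gamma^-$ belong to a tangled quadruple in $\Lambda$. Let $N$ be its complement, and put $Y=Y_{\gamma^+\gamma^-}$, so that $\Omega\subset N\subset Y$. The curves $\gamma^nc$, for $n\in\Z$, are freely homotopic in $A$. By Lemma~\ref{lem:dynamics}, they go out two different cusps of $N$ as $n\to\pm\infty$. By (F3), the curve $c$ is contractible in $N$, and hence in $Y$.

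Lemma~\ref{lem:dynamics} also shows that $\langle\gamma\rangle$ acts properly discontinuously on $Y$. The quotient is irreducible, and contains $A/\langle\gamma\rangle$ as a compressible torus. The fundamental group of this torus surjects onto $\langle\gamma\rangle$, so the torus does not lie in a ball. By (F1), it bounds a solid torus, whose fundamental group maps isomorphically onto $\langle\gamma\rangle$.

The preimage $W\subset Y$ of the solid torus is therefore simply connected, and $\partial W=A$. A limit photon meeting $W$ would lie inside $W$, because it is connected and misses $A\cup\gamma^+\cup\gamma^-$. This is impossible, as photons are not contractible. Thus $W\subset\Omega$, and $c$ is contractible in $\Omega$, a contradiction.
\end{proof}

\begin{lem}\label{lem:persist}
Conditions \textup{(T1)} and \textup{(T2)} pass to subgroups of finite index. If they hold for one Anosov representation, then they hold on its connected component in the space of Anosov representations.
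\end{lem}
\begin{proof}
A subgroup of finite index is Anosov and has the same limit photons. For four distinct points of $\partial\Gamma$, the ratios $p_1/p_3$ and $p_2/p_3$ are nonzero and depend continuously on the representation. Their signs are therefore constant on components.
\end{proof}

\section{Lightlike polygons}

We now construct groups satisfying (T1) and (T2), and prove Theorem~\ref{thm:main}.

Let $k\geq2$. A \emph{lightlike $2k$-gon} is a family of vectors $x_i\in\V$, indexed by $i\in\Z/2k\Z$, such that
\[ \omega(x_i,x_j)=0\quad\Longleftrightarrow\quad j-i\in\{0,\pm1\}. \]
Consecutive photons meet at the \emph{corners} $L_i=\R x_i+\R x_{i+1}$, and all other pairs are disjoint. Fix such a polygon and a fixed-point-free involution $i\mapsto\bar\imath$ of the indices.

\subsection{Pairing the corners}

For $\eps>0$, define $\pi_i\in\End(\V)$ by
\begin{equation}\label{eq:pi}
\pi_i(v)=\omega(x_{\bar\imath},v)\,(x_i+\eps x_{i+1})+\eps\,\omega(x_{\bar\imath+1},v)\,(x_i-\eps x_{i+1}).
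\end{equation}
This map has kernel $L_{\bar\imath}$ and image $L_i$. Expanding both sides shows that $\omega(\pi_iv,w)=\omega(\pi_{\bar\imath}w,v)$, that is, $\pi_i^*=-\pi_{\bar\imath}$.

For $\theta=\pm1$, consider the compact convex set
\[ B_i^\theta=\{x_i+\eps u\,x_{i+1}+w\ \mid\ |u-\theta|\leq\tfrac12,\ w\in\V,\ \|w\|\leq\eps^2\}. \]
When $\eps$ is small, $\Proj(B_i^\theta)$ is properly convex with nonempty interior. For $j\neq\bar\imath$, put
\[ \theta(i,j)=\begin{cases}-1&\text{if }j=\bar\imath-1,\\ +1&\text{otherwise.}\end{cases} \]

\begin{lem}\label{lem:boxes}
The following hold for all sufficiently small $\eps$.
\begin{enumerate}
\item Let $v\in B_i^{\pm1}$ and $v'\in B_j^\theta$. If $j-i\notin\{0,\pm1\}$, then $\omega(v,v')$ has the sign of $\omega(x_i,x_j)$. If $j=i+1$, it has the sign of $\theta\,\omega(x_i,x_{i+2})$.
\item Let $j\neq\bar\imath$. Then $\pi_i$ does not vanish on $B_j^{\pm1}$, and it maps $\Proj(B_j^{\pm1})$ into the interior of $\Proj(B_i^{\theta(i,j)})$.
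\end{enumerate}
\end{lem}
\begin{proof}
All implied constants depend only on the polygon. In (1), we have $\omega(v,v')=\omega(x_i,x_j)+O(\eps)$. If $j=i+1$, then
\[ \omega(v,v')=\eps u'\,\omega(x_i,x_{i+2})+O(\eps^2),\qquad |u'-\theta|\leq\tfrac12 . \]

For (2), let $v\in B_j^{\pm1}$, and put $r=\omega(x_{\bar\imath},v)$ and $s=\eps\,\omega(x_{\bar\imath+1},v)$. Then
\[ \pi_i(v)=(r+s)\,x_i+\eps\,(r-s)\,x_{i+1}. \]
There are three cases:
\begin{itemize}
\item if $j\neq\bar\imath\pm1$, then $|r|\asymp1$ and $s=O(\eps)$;
\item if $j=\bar\imath+1$, then $|r|\asymp\eps$ and $s=O(\eps^3)$;
\item if $j=\bar\imath-1$, then $r=O(\eps^2)$ and $|s|\asymp\eps$.
\end{itemize}
In each case $r+s\neq0$, and $(r-s)/(r+s)=\theta(i,j)+O(\eps)$.
\end{proof}

Fix such an $\eps$. We say that elements $g_i\in\Sp$ are \emph{adapted} to the polygon if $g_{\bar\imath}=g_i^{-1}$ and
\begin{equation}\label{eq:adapted}
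g_i\,\Proj(B_j^{\pm1})\subset\operatorname{int}\Proj(B_i^{\theta(i,j)})\qquad\text{whenever } j\neq\bar\imath .
\end{equation}
By Lemma~\ref{lem:boxes} and compactness, \eqref{eq:adapted} holds as soon as $[g_i]$ is close enough to $[\pi_i]$ in $\Proj(\End(\V))$. If $[g_i]$ is close to $[\pi_i]$, then $[g_i^{-1}]=[g_i^*]$ is close to $[\pi_{\bar\imath}]$. So it suffices to choose one element for each pair $\{i,\bar\imath\}$.

\begin{lem}\label{lem:exist}
Every neighborhood of $[\pi_i]$ contains the class of an element of $\Sp$. This element can be chosen in any given lattice $\Delta$.
\end{lem}
\begin{proof}
Let $L'$ be a Lagrangian complement to $L_{\bar\imath}$. The isomorphism $\pi_i\colon L'\to L_i$ between Lagrangian planes extends to some $h\in\Sp$. Let $a_\lambda\in\Sp$ act by $\lambda$ on $L'$ and by $\lambda^{-1}$ on $L_{\bar\imath}$. Then $\lambda^{-1}ha_\lambda\to\pi_i$ as $\lambda\to\infty$.

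Let $U$ be a small neighborhood of the identity. By the Howe-Moore theorem \cite{HM}, the action of $\Sp$ on $\Delta\backslash\Sp$ is mixing. So $Uha_\lambda U^{-1}$ meets $\Delta$ for all large $\lambda$. The elements of this set are projectively close to $\pi_i$.
\end{proof}

\begin{prop}\label{prop:anosov}
Adapted elements generate a free Anosov group $\Gamma$ of rank $k$. The limit photon of an infinite reduced word $g_ig_j\cdots$ lies in $\Proj(B_i^{\theta(i,j)})$.
\end{prop}
\begin{proof}
By Birkhoff's theorem \cite{Birkhoff}, the finitely many maps in \eqref{eq:adapted} contract the Hilbert metrics of the interiors by a common factor $\kappa<1$. Let $\gamma=g_{i_1}\cdots g_{i_n}$ be a reduced word with $n\geq2$. Let $v$ be a unit vector proportional to $x_{i_n}+\eps x_{i_n+1}$. The successive images of $[v]$ stay in fixed compact subsets of the interiors, where the Hilbert metrics are comparable to the round metric. Hence $[\gamma v]\in\Proj(B_{i_1}^{\theta(i_1,i_2)})$, and the derivative of $\gamma$ at $[v]$ has norm at most $C\kappa^n$, with $C$ independent of $\gamma$.

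This derivative is $w\mapsto\Pi(\gamma w)/\|\gamma v\|$ for $w\perp v$, where $\Pi$ is the Euclidean orthogonal projection with kernel $\R\gamma v$. The map $\Pi\gamma$ kills $v$. It differs from $\gamma$ by a map of rank one, so its norm is at least $\sigma_2(\gamma)$. Therefore
\[ \frac{\sigma_2(\gamma)}{\sigma_1(\gamma)}\leq\frac{\sigma_2(\gamma)}{\|\gamma v\|}\leq C\kappa^n, \]
and the representation is Anosov. The middle term also bounds the sine of the angle between $\gamma v$ and the major axis of the image of the unit ball. The second assertion follows by letting $n\to\infty$.
\end{proof}

\subsection{Tangled limit photons}

Let $\Lambda_i\subset\Lambda$ be the \emph{branch} of limit photons whose words begin with $g_i$. The \emph{type} of the photon with word $g_ig_j\cdots$ is $\theta(i,j)$. Both types occur in every branch, as one sees by taking $j=\bar\imath\pm1$. We represent a photon of type $\theta$ in $\Lambda_i$ by a vector in $B_i^\theta$.

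By Lemma~\ref{lem:boxes}, the sign of the product between two distinct nonconsecutive branches is constant. Between $\Lambda_i$ and $\Lambda_{i+1}$, the sign depends only on the type of the photon in $\Lambda_{i+1}$, and it changes with that type.

\begin{lem}\label{lem:complete}
Let $[v_1]\in\Lambda_i$ and $[v_4]\in\Lambda_j$, where $j\notin\{i,i+1\}$. There exist $[v_2]\in\Lambda_{i+1}$ and $[v_3]\in\Lambda_{i+2}$ such that the four photons are tangled.
\end{lem}
\begin{proof}
The signs of $\omega(v_1,v_3)$, $\omega(v_4,v_2)$ and $\omega(v_1,v_4)$ do not depend on the choice of $v_2$ and $v_3$. The sign of $\omega(v_2,v_3)$ is controlled by the type of $v_3$. We can therefore fix $v_3$ so that $p_2$ and $p_3$ have the same sign, whatever $v_2$ is.

Then $[v_3]\neq[v_4]$, since otherwise $p_2=-p_3$. So $\omega(v_3,v_4)\neq0$. The type of $v_2$ controls the sign of $\omega(v_1,v_2)$, and we choose it so that $p_1$ has the same sign as $p_2$.
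\end{proof}

\begin{prop}\label{prop:T}
A group generated by adapted elements satisfies \textup{(T1)} and \textup{(T2)}.
\end{prop}
\begin{proof}
The action of $\Gamma$ preserves tangled quadruples. Given two distinct limit photons, remove the common prefix of their words, so that they lie in distinct branches $\Lambda_i$ and $\Lambda_j$. After exchanging them if necessary, $j\neq i+1$. Lemma~\ref{lem:complete} now gives (T2).

For (T1), color $\Lambda$ with two colors so that each color class is closed and nonempty. Call a finite reduced word \emph{mixed} if both colors occur among the limit photons beginning with it. The empty word is mixed. By compactness there are only finitely many mixed words, and we translate the coloring by the inverse of a longest one. After this, there are $2k-1$ consecutive branches which are each monochrome, and both colors occur among them.

Suppose first that some color meets only one branch, which we call $\Lambda_{i+2}$. That color class is then exactly $\Lambda_{i+2}$. Lemma~\ref{lem:complete} with $j=i+2$ gives a tangled quadruple with two photons of each color.

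Otherwise each color meets at least two branches. Since $2k-1\geq3$, there are three monochrome branches $\Lambda_i,\Lambda_{i+1},\Lambda_{i+2}$ which do not all have the same color. One color appears on exactly one of them. Choose a photon $[v_4]$ of that color in a fourth branch, and any $[v_1]\in\Lambda_i$. Lemma~\ref{lem:complete} again gives the required quadruple.
\end{proof}

\subsection{Quadrilaterals}

Let $x_0,\dots,x_3$ be a basis with $\omega(x_0,x_2)=\omega(x_1,x_3)=1$ and $\omega(x_i,x_{i+1})=0$, and let $\bar\imath=i+2$. Put
\[ A_0=\begin{pmatrix}1&\eps\\ \eps&-\eps^2\end{pmatrix},\qquad
   A_1=\begin{pmatrix}1&-\eps\\ \eps&\eps^2\end{pmatrix}. \]
For $i=0,1$, let $g_i$ have the matrix
\[ \begin{pmatrix}\lambda A_i&0\\0&\lambda^{-1}(A_i^{T})^{-1}\end{pmatrix} \]
in the symplectic basis $(x_0,x_1,x_2,x_3)$ if $i=0$, and $(x_1,x_2,x_3,-x_0)$ if $i=1$. Then $\lambda^{-1}g_i\to-\pi_i$ as $\lambda\to\infty$. So these elements and their inverses are adapted when $\eps$ is small and $\lambda$ is large in terms of $\eps$.

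By Proposition~\ref{prop:T} and Theorem~\ref{thm:criterion}, the group $\langle g_0,g_1\rangle$ has a hyperbolic quotient. By Lemma~\ref{lem:exist}, adapted elements can also be found in any lattice. A free group of rank $2$ has finite-index subgroups of every rank $k\geq2$, and the components of the space of Anosov representations are open. Lemma~\ref{lem:persist} thus completes the proof of the first two items of Theorem~\ref{thm:main}.

\subsection{Polygons with rotational symmetry}

It remains to prove the third item. Let $n$ be an odd prime and $\zeta=e^{2\pi\ii/n}$. Take $\V=\C^2$ and $\omega=\operatorname{Im}H$, where
\[ H(z,w)=z_1\overline{w_1}-z_2\overline{w_2}. \]
Multiplication by $\zeta$ is an element $Q\in\Sp$ of order $n$. For a large real number $R$, put
\[ x_0=(1,0),\quad x_1=\Big(1,\frac{1-\ii}{R}\Big),\quad x_2=(\ii,R),\quad x_3=\Big(\zeta,\frac{1-\ii\zeta}{R}\Big), \]
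and extend the sequence by $x_{i+4}=Qx_i$.

\begin{lem}
For large $R$, the vectors $x_i$ form a lightlike $4n$-gon.
\end{lem}
\begin{proof}
We have $\omega(x_i,x_{j+4m})=\operatorname{Im}\big(\zeta^{-m}H(x_i,x_j)\big)$, and $\zeta^m$ is real only when $n$ divides $m$. The numbers $H(x_i,x_i)$ are real and nonzero. The numbers $H(x_i,x_{i+1})$, for $i=0,1,2,3$, equal $1,-1,-1,1$.

It remains to check that
\[ H(x_0,x_2)=-\ii\qquad\text{and}\qquad H(x_1,x_3)=\bar\zeta-R^{-2}(1-\ii)(1+\ii\bar\zeta) \]
lie on none of the lines $\R\zeta^m$. For the first number, this holds because $n$ is odd. The product $(1-\ii)(1+\ii\bar\zeta)$ is nonzero with argument $-\pi/n$. So the second number is close to $\bar\zeta$ but does not lie on $\R\bar\zeta$.
\end{proof}

Pair $i$ with $i+2$ whenever $i\equiv0$ or $1$ modulo $4$. Then $\pi_{i+4}=Q\pi_iQ^{-1}$. By Lemma~\ref{lem:exist}, we can choose adapted elements with $g_{i+4}=Qg_iQ^{-1}$. They generate a group $\Gamma$ which is normalized by $Q$, and $M_n=\Omega/\Gamma$ is hyperbolic.

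The complex line $P=\C\cdot(1,1)$ is an oriented Lagrangian plane fixed by $Q$. If a limit photon $a$ passed through $P$, then so would the limit photon $Qa\neq a$. Since limit photons are disjoint, $P\in\Omega$. Thus $Q$ induces a diffeomorphism of $M_n$ with a fixed point, and an automorphism $\varphi$ of $\pi_1(M_n)$ with $\varphi^n=1$. This automorphism is nontrivial, because it descends to conjugation by $Q$ on $\Gamma$.

By Mostow rigidity, $\varphi$ is conjugation by an isometry $f$ of hyperbolic $3$-space. The isometry $f$ has odd order $n$, so it is a rotation. The lattice generated by $\pi_1(M_n)$ and $f$ is commensurable with $\pi_1(M_n)$. Its invariant trace field contains $\operatorname{tr}(f)^2$, and hence $\cos(2\pi/n)$. This field therefore has degree at least $(n-1)/2$ over $\mathbb{Q}$.

The invariant trace field is a number field which depends only on the commensurability class \cite[Chapter~3]{MR}. So the manifolds $M_n$ lie in infinitely many classes. This completes the proof of Theorem~\ref{thm:main}.

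\section{Crooked surfaces}

In this section we compare our groups with Schottky groups. We identify a crooked surface in $\Ein$ with its preimage in $X$. It has two sides \cite{CFL}.

A \emph{Schottky domain} for a free Anosov group is given by a free basis $h_1,\dots,h_k$ and $2k$ disjoint compact regions $D_i^\pm\subset X$, with boundaries in $\Omega$, such that $h_i(D_i^-)=X\setminus\operatorname{int}D_i^+$.

\begin{thm}\label{thm:crooked}
Let $\Gamma$ be a free Anosov group of rank at least $2$ satisfying \textup{(T1)}. Then $\Gamma$ has no Schottky domain bounded by tori or crooked surfaces. The same holds for its subgroups of finite index, and for all their deformations through Anosov representations.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:persist}, it suffices to treat $\Gamma$. In a Schottky domain, $h_i^m(\partial D_i^+)\subset D_i^+$ for all $m>0$. By Lemma~\ref{lem:dynamics}, the photon $h_i^+$ meets $D_i^+$, and so lies in it. Likewise $h_i^-\subset D_i^-$. Thus $\partial D_i^+$ has limit photons on both sides. By Lemma~\ref{lem:notorus}, it is not a torus.

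Suppose that it is a crooked surface. We use the description of the photons avoiding a crooked surface due to Burelle-Charette-Francoeur-Goldman \cite[Section~5]{BCFG}. After possibly replacing $\omega$ by $-\omega$, there are linear coordinates $v=(a,b,c,d)$ in which
\[ \omega(v,v')=ad'-da'+bc'-cb', \]
and in which $[v]$ misses the surface if and only if $ac>0$ and $bd<0$. Normalize these vectors so that $a,c>0$. They form two convex sets, one with $b>0>d$ and the other with $b<0<d$. Photons on opposite sides of the surface belong to different sets.

If $v$ is in the first set and $v'$ is in the second, then every term of $\omega(v,v')$ is positive. So if $[v_1],[v_2]$ lie on one side and $[v_3],[v_4]$ on the other, then $p_2<0<p_3$. No such quadruple is tangled, which contradicts (T1).
\end{proof}

\end{document}
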